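\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\title{On the Yamabe problem and the positive mass theorem for edge-cone metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study the Yamabe problem for metrics with a cone angle less than $2\pi$ along a submanifold of codimension two. In dimension three, we blow up conformally at a point of the edge and prove a positive mass theorem for the resulting conical end. The hypothesis is topological: for a knot, it says that the meridian is nontrivial in the fundamental group of the complement. As an application, a Yamabe minimizer exists for every edge-cone metric along any link in a closed orientable $3$-manifold without an $\Sp^2\times\Sp^1$ summand. The hypothesis cannot be dropped: for every angle less than $2\pi$, we construct a metric on $\Sp^2\times\Sp^1$ with negative mass and no minimizer. This determines exactly the knots along which minimizers always exist. In addition, we show that in every dimension $n\geq3$ there is a closed orbifold whose Yamabe constant is not attained.
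\end{abstract}
\maketitle

\section{Introduction}

Edge-cone metrics are the simplest metrics whose singular set has positive dimension. They occur as cone manifolds in three-dimensional topology, as K\"ahler metrics with a cone angle along a divisor, and as cosmic strings; see \cite{AL}. We are interested in the Yamabe problem for such metrics. Unless stated otherwise, $M$ is a closed, connected, orientable $3$-manifold and $\Sigma=\Sigma_0\cup\dots\cup\Sigma_m$ is a link in $M$.

\begin{definition}\label{def edge}
Let $0<\beta_i<1$. A smooth metric $g$ on $M\setminus\Sigma$ is an \textbf{edge-cone metric} with angles $2\pi\beta_i$ if each $\Sigma_i$ has a tubular neighborhood with cylindrical coordinates $(\rho,\theta,t)$ in which
\[
g=g_{\beta_i}+h,\qquad g_\beta=d\rho^2+\beta^2\rho^2(d\theta+\tau\,dt)^2+dt^2,
\]
\[
|h|+\rho|\nabla h|+\rho^2|\nabla^2h|\leq C\rho^2 .
\]
Here $\tau$ is a constant, and the norms and derivatives are those of the flat metric $g_{\beta_i}$. We write $\beta(y)=\beta_i$ for $y\in\Sigma_i$.
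\end{definition}

This class contains all Riemannian orbifold metrics with singular set $\Sigma$, for which $\beta_i=1/k_i$. In dimension $n>3$ we only use the product of a closed manifold with a surface that has one cone point.

An edge-cone metric is bi-Lipschitz to a smooth metric, and its scalar curvature $R$ is bounded on $M\setminus\Sigma$. Put $a=\frac{4(n-1)}{n-2}$ and $2^*=\frac{2n}{n-2}$. The \textbf{Yamabe constant} is
\[
Y(M,[g])=\inf_{0\neq u\in H^1(M)}\frac{Q(u)}{\|u\|_{2^*}^2},\qquad Q(u)=\int_{M\setminus\Sigma}\big(a|\nabla u|^2+Ru^2\big)\,dv_g .
\]
A \textbf{minimizer} gives a conformal metric of constant scalar curvature. Let $Y_n$ be the Yamabe constant of the round sphere, and set
\[
Y_*=(\min_i\beta_i)^{2/n}\,Y_n .
\]
Then $Y(M,[g])\leq Y_*$, and a minimizer exists if the inequality is strict. This follows from the work of Akutagawa--Carron--Mazzeo \cite{ACM} and Mondello \cite{Mo} on stratified spaces.

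For smooth metrics, Aubin \cite{Au} and Schoen \cite{Sc} proved the strict inequality for every conformal class other than that of the sphere. For isolated singularities, there are existence results in \cite{AB}, \cite{Ak}, \cite{FM}, and Viaclovsky \cite{Vi} found four-dimensional counterexamples. Less is known for edges. Akutagawa--Mondello \cite{AM} treated the standard edge-cone sphere, which has a minimizer for angles below $2\pi$ and none for angles at least $4\pi$. Three-dimensional orbifolds with a finite manifold cover fall under the equivariant theory of Hebey--Vaugon \cite{HV}. To our knowledge, it has remained open whether a minimizer always exists when the angles are less than $2\pi$, even in dimension three.

Our starting point is an idea of X.~Wang \cite{Wa}, who studied locally conformally flat orbifolds with isolated singularities and positive scalar curvature. Wang blows up a singular point with the Green's function and shows that the group of the resulting end injects into the fundamental group. The positive mass theorem and the solution of the Yamabe problem follow from this injectivity. We show that the same principle governs edges, with no conformal flatness. Here injectivity is not automatic, and for a general angle there is no manifold cover to pass to. The appropriate condition is the following.

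\begin{definition}\label{def stable}
The component $\Sigma_0$ is \textbf{unstable} if there are an embedded $2$-sphere $S\subset M$ transverse to $\Sigma$ and a point $x\in S\cap\Sigma_0$ such that
\[
\sum_{y\in (S\cap\Sigma)\setminus\{x\}}\big(1-\beta(y)\big)<1-\beta_0 .
\]
Otherwise $\Sigma_0$ is \textbf{stable}.
\end{definition}

\begin{remark}\label{meaning}
A separating sphere meets $\Sigma_0$ an even number of times. So every component is stable if $M$ has no $\Sp^2\times\Sp^1$ summand. By Dehn's lemma, a knot is stable if and only if its meridian is nontrivial in $\pi_1(M\setminus\Sigma)$. For an orbifold, the sphere $S$ above is a teardrop or a spindle with unequal orders, that is, a bad suborbifold. In general, the inequality in Definition \ref{def stable} violates the condition of Troyanov and Luo--Tian \cite{Tr}, \cite{LT} for the existence of a spherical cone metric on $S$.
\end{remark}

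\subsection{Mass results}

Suppose $Y(M,[g])>0$ and $p\in\Sigma_0$. The Green's function of the conformal Laplacian has an expansion $G_p=r^{-1}+A(p)+o(1)$ at $p$; see Section \ref{sec green}. The blow-up $G_p^4g$ is scalar-flat and has one end, which is asymptotic to the product of a flat cone and a line. We call $A(p)$ its \textbf{mass}.

\begin{theorem}\label{PMT}
Let $g$ be an edge-cone metric with $Y(M,[g])>0$, and let $\Sigma_0$ be stable. Then $A(p)\geq0$ for every $p\in\Sigma_0$. If $A(p)=0$, then $G_p^4g$ is flat on $M\setminus\Sigma$.
\end{theorem}

Theorem \ref{PMT} will be proved in Section \ref{sec PMT}.

\begin{remark}
The proof uses Lohkamp's reduction \cite{Lo} and the minimal surface method of Schoen--Yau \cite{SY}. Li--Mantoulidis \cite{LM} smooth edges in order to study positive scalar curvature; we also need to keep track of the curvature that the smoothing creates. Incompressibility hypotheses appear in the positive mass theorems of Chen--Liu--Shi--Zhu \cite{CLSZ} for smooth manifolds with fibered ends.
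\end{remark}

\subsection{Yamabe results}

Our first application is an Aubin--Schoen theorem for edges.

\begin{theorem}\label{existence}
Suppose that some component of $\Sigma$ with the smallest angle is stable. Then every edge-cone metric $g$ with these angles has a minimizer. Moreover, $Y(M,[g])<Y_*$ unless $g$ is locally conformally flat on $M\setminus\Sigma$.
\end{theorem}

Theorem \ref{existence} will be proved in Section \ref{sec existence}. It applies, for example, to every link in $\Sp^3$ with arbitrary angles less than $2\pi$.

Without stability, both theorems fail. Let $\sigma(M')$ denote the supremum of the Yamabe constants of smooth metrics on $M'$.

\begin{theorem}\label{counter3}
Let $0<\beta<1$, and let $M'$ be a closed orientable $3$-manifold with $\sigma(M')>\beta^{2/3}Y_3$; for example, $M'=\Sp^3$. Then $M=(\Sp^2\times\Sp^1)\#M'$ has an edge-cone metric of angle $2\pi\beta$ along $\Sigma=\{\mathrm{pt}\}\times\Sp^1$ such that $Y(M,[g])=Y_*$, there is no minimizer, and $A(p)<0$ for all $p\in\Sigma$.
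\end{theorem}

Together, these results give a complete answer for knots.

\begin{corollary}\label{knots}
For a knot $\Sigma\subset M$, the following are equivalent.
\begin{enumerate}[(i)]
\item Every edge-cone metric along $\Sigma$, with any angle less than $2\pi$, has a minimizer.
\item The meridian of $\Sigma$ is nontrivial in $\pi_1(M\setminus\Sigma)$, or $M$ has no smooth metric of positive scalar curvature.
\end{enumerate}
\end{corollary}

The failure also occurs in higher dimensions.

\begin{theorem}\label{countern}
Let $n\geq4$. For all sufficiently small $\beta$, there is an edge-cone metric on $\Sp^2\times\Sp^{n-2}$, of angle $2\pi\beta$ along $\{\mathrm{pt}\}\times\Sp^{n-2}$, which has no minimizer.
\end{theorem}

Theorems \ref{counter3} and \ref{countern} and Corollary \ref{knots} will be proved in Section \ref{sec examples}.

\begin{remark}
For $\beta=1/k$ these examples are Riemannian orbifolds. We know of no earlier orbifold without a minimizer in dimension three, or in any odd dimension. The negative mass has a counterpart in physics, where a cosmic string can break and end on a pair of black holes \cite{EHKT}.

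Our negative results concern minimizers. We do not decide whether every such class contains a non-minimizing metric of constant scalar curvature. We also do not treat singular graphs with vertices, or existence for $n\geq4$.
\end{remark}

\section{Preliminaries}

\subsection{Yamabe constant}

The operator $L=-a\Delta+R$ is uniformly elliptic and in divergence form, with bounded coefficients. We use the H\"older estimate, the Harnack inequality and the strong maximum principle for such operators freely; see \cite[Chapter 8]{GT}. We recall the existence criterion and the reason for it.

\begin{lemma}[\cite{ACM}, \cite{Mo}]\label{criterion}
We have $Y(M,[g])\leq Y_*$, and a minimizer exists if the inequality is strict. Up to sign, every minimizer is positive and H\"older continuous on $M$, and smooth on $M\setminus\Sigma$.
\end{lemma}

\begin{proof}
Consider $d\rho^2+\beta^2\rho^2d\theta^2+g_{\R^{n-2}}$. Its volume form is $\beta$ times the Euclidean one, and $|\nabla u|$ is at least the Euclidean norm of the gradient. Hence
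\[
a\int|\nabla u|^2\geq\beta^{2/n}Y_n\|u\|_{2^*}^2
\]
on this model, with equality for the radial functions $(\lambda^2+r^2)^{-\frac{n-2}2}$. Concentrating these at a point of $\Sigma$ gives $Y(M,[g])\leq Y_*$.

A partition of unity gives $(Y_*-\eta)\|u\|_{2^*}^2\leq Q(u)+C_\eta\|u\|_2^2$ for every $\eta>0$. So, by the Brezis--Lieb lemma, minimizing sequences have convergent subsequences when $Y(M,[g])<Y_*$. If $u$ is a minimizer, then so is $|u|$. It is bounded by Trudinger's argument, and the remaining statements follow from elliptic theory.
\end{proof}

\subsection{Smoothing the edges}

In the next lemma, $(X,g)$ is a compact $3$-manifold with an edge-cone metric. It may have boundary, provided that near $\partial X$ the metric is a product with normal coordinate $t$, and $h=0$, $\tau=0$ there.

\begin{lemma}\label{smoothing}
For small $\epsilon$ there are a smooth metric $g_\epsilon$ on $X$, which is a product near $\partial X$, and a smooth function $k_\epsilon\geq0$, with the following properties.
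\begin{enumerate}[(i)]
\item The metric $g_\epsilon$ equals $g$, and $k_\epsilon$ vanishes, outside the tubes $\{\rho\leq\epsilon\}$.
\item Let $S$ be a closed embedded surface in the interior of $X$. After an isotopy of $\Sigma$ within the tubes, $\Sigma$ is transverse to $S$ and
\[
\int_Sk_\epsilon\,dA_{g_\epsilon}\geq2\pi\sum_{y\in S\cap\Sigma}\big(1-\beta(y)\big).
\]
\item Let $V$ be bounded. If $\int8|\nabla u|^2+(R_g-V)u^2$ is positive definite on $H^1(X)$, then for small $\epsilon$ so is the form $\int8|\nabla u|^2+(R_{g_\epsilon}-2k_\epsilon-V)u^2$ of the metric $g_\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
First cut off $h$ between $\rho=\epsilon/2$ and $\rho=\epsilon$. By Definition \ref{def edge}, the scalar curvature stays bounded independently of $\epsilon$.

Next replace the cone $\{\rho\leq\epsilon/4\}$ by a smooth rotationally symmetric disk $(D_i,ds^2+\phi^2d\theta^2)$ of curvature $K\geq0$. We take a scaled copy of a fixed disk that agrees with the cone near its boundary. By Gauss--Bonnet, $\int_{D_i}K=2\pi(1-\beta_i)$. On the inner tube, put
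\[
g_\epsilon=ds^2+\phi^2(d\theta+\tau\,dt)^2+dt^2,\qquad k_\epsilon=K\sqrt{1+\tau^2\phi^2}.
\]
This metric is locally a product, so $R_{g_\epsilon}=2K$ there. Since $K=O(\epsilon^{-2})$ and $\phi=O(\epsilon)$, the function $R_{g_\epsilon}-2k_\epsilon$ is uniformly bounded on $X$.

The function $k_\epsilon$ is the norm of the pull-back of $K\,dA$ under the projection $(s,\theta,t)\mapsto(s,\theta)$. Let $N_i(z)$ be the number of points of $S$ over $z\in D_i$. The area formula gives
\[
\int_Sk_\epsilon\,dA\geq\sum_i\int_{D_i}K(z)N_i(z)\,dA(z).
\]
Move $\Sigma_i$ to the fiber over an interior regular value at which $N_i$ is least. This proves (ii).

Suppose (iii) fails along a sequence $\epsilon\to0$. Choose $u_\epsilon$ of unit $L^2$ norm and nonpositive energy. The metrics $g_\epsilon$ are uniformly bi-Lipschitz to $g$ and the potentials are uniformly bounded. So a subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $u\neq0$. Outside any fixed tube the two forms eventually agree. By lower semicontinuity $u$ has nonpositive energy for $g$, a contradiction.
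\end{proof}

\section{Conical ends and edge singularities}\label{sec green}

In this section $n=3$ and $Y(M,[g])>0$, so $Q$ is positive definite. We write $Q(\cdot,\cdot)$ for the associated bilinear form.

\subsection{The Green's function}

Fix $p\in\Sigma_0$ and write $\beta=\beta_0$. Near $p$ we may assume $t(p)=0$ and, after replacing $\theta$ by $\theta+\tau t$, that $\tau=0$. Put $r=(\rho^2+t^2)^{1/2}$. For the metric $g_\beta$ we have $-8\Delta r^{-1}=32\pi\beta\,\delta_p$.

Let $\Gamma$ be a positive function on $M\setminus\{p\}$ which is a smooth function of $r$ in a small ball, equals $r^{-1}$ near $p$, and is constant outside the ball. Since $g=g_\beta+O(r^2)$, every Lipschitz function $\varphi$ satisfies
\[
Q(\Gamma,\varphi)=32\pi\beta\,\varphi(p)+F(\varphi),\qquad F(\varphi)=\int E\cdot\nabla\varphi+e\varphi,
\]
where $|E|\leq C$ and $|e|\leq C\Gamma$. Let $v\in H^1$ solve $Q(v,\cdot)=-F$. It is H\"older continuous. We define
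\[
G_p=\Gamma+v,\qquad A(p)=v(p).
\]
Then $LG_p=32\pi\beta\,\delta_p$, and neither $G_p$ nor $A(p)$ depends on the choice of $\Gamma$. The negative part of $G_p$ lies in $H^1$ and has zero energy, so it vanishes. By the Harnack inequality, $G_p>0$.

\begin{lemma}\label{flatten}
There are edge-cone metrics $g_s$, $s\to0$, which equal $g_\beta$ near $p$, have positive Yamabe constant, and whose masses at $p$ converge to $A(p)$.
\end{lemma}

\begin{proof}
Put $g_s=g_\beta+\chi(r/s)h$ near $p$, where $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. The bounds of Definition \ref{def edge} hold uniformly in $s$. So $g_s\to g$ uniformly, and the scalar curvatures are bounded and agree with $R_g$ for $r\geq s$. Hence $Q_{g_s}\to Q$ as forms on $H^1$.

The data $E_s$ and $e_s$ obey the same bounds as $E$ and $e$, and agree with them for $r\geq s$. Thus $v_s\to v$ in $H^1$. The functions $v_s$ are uniformly H\"older continuous, so $v_s(p)\to v(p)$.
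\end{proof}

\subsection{The connection with the Yamabe constant}

We now carry out Schoen's test function argument \cite{Sc} in a form that needs no pointwise bound on $\nabla v$.

\begin{lemma}\label{test}
If $A(p)>0$, then $Y(M,[g])<\beta^{2/3}Y_3$.
\end{lemma}

\begin{proof}
Let $U=(\lambda^2+r^2)^{-1/2}$, so that $-8\Delta U=24\lambda^2U^5$ for $g_\beta$. Let $\chi$ be a radial cutoff function, supported where $\Gamma=r^{-1}$ and equal to $1$ on a fixed ball $B$ about $p$. Put
\[
\Gamma_\lambda=\Gamma+\chi\,(U-r^{-1}),\qquad u=\Gamma_\lambda+v.
\]
As above,
\[
Q(u,\varphi)=24\lambda^2\int_BU^5\varphi\,dv_{g_\beta}+\int E_\lambda\cdot\nabla\varphi+e_\lambda\varphi,
\]
where $E_\lambda$ and $e_\lambda$ are supported in $\operatorname{supp}\chi$ and
\[
|E_\lambda|\leq\frac{C\lambda^2}{(\lambda+r)^2},\qquad |e_\lambda|\leq\frac{C\lambda^2}{r(\lambda+r)^2}.
\]
The last integral is $O(\lambda)$ for $\varphi=\Gamma_\lambda$. It is $o(1)$ for $\varphi=v$, because $v\in H^1\cap L^\infty$.

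On the whole model we have $I:=\int U^6=\frac{\beta\pi^2}{4\lambda^3}$ and $\lambda^2\int U^5=\frac{4\pi\beta}3$. Since $v$ is continuous at $p$,
\[
Q(u)=24\lambda^2I+32\pi\beta A(p)+o(1).
\]
On $B$ we have $u^6\geq U^6+6U^5v$ and $dv_g=(1+O(r^2))\,dv_{g_\beta}$. Hence
\[
\int u^6\,dv_g\geq I+8\pi\beta A(p)\lambda^{-2}+o(\lambda^{-2}).
\]
Finally, $24\lambda^2I^{2/3}=\beta^{2/3}Y_3$. Therefore
\[
\frac{Q(u)}{\|u\|_6^2}\leq\beta^{2/3}Y_3\Big(1-\frac{16}{3\pi}A(p)\lambda+o(\lambda)\Big). \qedhere
\]
\end{proof}

\begin{remark}\label{potential}
The definition of the mass and the proof of Lemma \ref{test} use only that $R$ is bounded and $Q$ is positive definite. They apply to any other potential with these two properties.
\end{remark}

\section{The positive mass theorem for stable edges}\label{sec PMT}

\begin{proof}[Proof of Theorem \ref{PMT}]
Suppose $A(p)<0$. We will find a sphere as in Definition \ref{def stable}. By Lemma \ref{flatten}, we may assume that $g=g_{\beta_0}$ on a ball about $p$. Choose $\Gamma$ to be constant outside this ball, and put $g'=\Gamma^4g$ on $M\setminus\{p\}$. The inversion
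\[
(\rho',t')=(\rho,-t)/r^2
\]
identifies the end of $g'$ isometrically with an exterior region of the flat model $d\rho'^2+\beta_0^2\rho'^2d\theta^2+dt'^2$.

The metric $g'$ is again an edge-cone metric. To see this, write $\Gamma^4=e^{2f}$ and $f_0=f|_{\rho=0}$. It has the form of Definition \ref{def edge} in any coordinates
\[
\rho'=e^{f_0}\rho+O(\rho^3),\qquad t'=\int e^{f_0}dt-\tfrac12f_0'e^{f_0}\rho^2+O(\rho^4),
\]
with $\rho'/\rho$ and $t'$ smooth in $(\rho^2,t)$. The inversion is of this form, and its higher order terms can be cut off. So we may use the inverted coordinates far out in the end.

\medskip
\textbf{Step 1: a supersolution.} The function $U=G_p/\Gamma$ solves $L_{g'}U=0$. Near $p$ it is $g'$-harmonic and equals $1+rv$. Since $v(p)<0$, there are a small $r_1$ and an $\eta>0$ such that $U\leq1-2\eta$ on $\{r=r_1\}$, while $U\to1$ at $p$. Define
\[
\tilde U=\min\{U,1-\eta\}\ \text{ on }\{r\leq r_1\},\qquad \tilde U=U\ \text{ elsewhere}.
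\]
This is a positive weak supersolution of $L_{g'}$, and it is constant far out in the end. It is not a solution, by the strong maximum principle on $\{0<r<r_1\}$.

\medskip
\textbf{Step 2: closing the end.} Let $\mathcal C\subset M\setminus\{p\}$ be the compact region bounded by the cylinder $\partial\{\rho'\leq T,\ |t'|\leq T\}$. We take $T$ so large that, near and outside $\partial\mathcal C$, the metric is the flat model and $\tilde U$ is constant.

Let $D$ be a rotationally symmetric disk of curvature $K_D\geq0$ that smoothly closes off the flat cone beyond $\rho'=T$. By Gauss--Bonnet,
\begin{equation}\label{capcurv}
\int_DK_D=2\pi(1+\beta_0).
\end{equation}
Glue $D\times[-T,T]$ to the side $\{\rho'=T\}$ of $\mathcal C$, and call the result $(X,g')$. Its boundary consists of two spheres, and $g'$ is a product near them. Extend $K_D$ to $X$ by zero, and extend $\tilde U$ as a constant.

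The potential $R_{g'}-2K_D$ vanishes on $D\times[-T,T]$. So $\tilde U$ is a positive supersolution, but not a solution, of the Neumann problem for $-8\Delta+R_{g'}-2K_D$ on $X$. Pairing it with the first Neumann eigenfunction shows that the first eigenvalue is positive.

\medskip
\textbf{Step 3: a minimal sphere.} Apply Lemma \ref{smoothing} with $V=2K_D$, and put $k=k_\epsilon+K_D$. For small $\epsilon$, the operator $L_{g_\epsilon}-2k$ has positive first Neumann eigenvalue. The same holds for the boundary condition $\partial_\nu\varphi=\eta'\varphi$, where $\nu$ is the outward normal and $\eta'>0$ is small. Let $\varphi>0$ be the first eigenfunction for this condition. Then $\hat g=\varphi^4g_\epsilon$ is smooth, has strictly mean convex boundary, and satisfies
\[
R_{\hat g}>2\varphi^{-4}k.
\]

Minimize $\hat g$-area in the homology class of one boundary sphere. The minimizer is a smooth, embedded, oriented, stable minimal surface in the interior of $X$, possibly disconnected and with multiplicities. Its intersection number with each segment $\{z\}\times[-T,T]$, $z\in D$, is $\pm1$. So some component $S$ has odd intersection number with all these segments. The stability inequality with test function $1$, the Gauss equation and Gauss--Bonnet give
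\[
\int_Sk\,dA_{g_\epsilon}<\frac12\int_SR_{\hat g}\,dA_{\hat g}\leq2\pi\chi(S).
\]
Hence $S$ is a sphere and $\int_Sk\,dA_{g_\epsilon}<4\pi$.

Let $N$ be the least number of points in which $S$ meets a segment $\{z\}\times[-T,T]$ that is transverse to it. By the area formula and \eqref{capcurv}, $\int_SK_D\,dA\geq2\pi(1+\beta_0)N$. Together with Lemma \ref{smoothing}(ii), this gives
\[
(1+\beta_0)N+\sum_{y\in S\cap\Sigma}\big(1-\beta(y)\big)<2,
\]
after an isotopy of $S$ supported near $\Sigma$. Since $N$ is odd, we conclude that $N=1$ and
\begin{equation}\label{deficit}
\sum_{y\in S\cap\Sigma}\big(1-\beta(y)\big)<1-\beta_0 .
\end{equation}

\medskip
\textbf{Step 4: returning to $M$.} Take a segment $\{z\}\times[-T,T]$ which meets $S$ transversely once. By an isotopy supported away from $\Sigma$, expand a thin neighborhood of this segment to $D\times[-T,T]$. Then $S\cap\mathcal C$ is an embedded disk, and its boundary is an essential curve on the side of $\mathcal C$.

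The closure of $M\setminus\mathcal C$ is a ball about $p$ which meets $\Sigma$ in an unknotted arc of $\Sigma_0$. In this ball, the curve bounds a disk that meets $\Sigma$ transversely in a single point $x$. The union of the two disks is an embedded sphere in $M$. By \eqref{deficit}, $\Sigma_0$ is unstable. This contradiction proves $A(p)\geq0$.

\medskip
\textbf{Step 5: zero mass.} Suppose $A(p)=0$. Let $g_s=g+s\gamma$, where $\gamma$ is a symmetric tensor with compact support in $M\setminus\Sigma$. For small $s$ the Yamabe constant stays positive, so the mass $A_s$ is nonnegative and has a minimum at $s=0$. Differentiate $L_{g_s}G_s=32\pi\beta_0\delta_p$ and use the Green representation formula. With $\bar g=G_p^4g$, which is scalar-flat, we obtain
\begin{align*}
0=32\pi\beta_0\,\frac{dA_s}{ds}\Big|_{s=0}
&=-\frac{d}{ds}\Big|_{s=0}\int_{\operatorname{supp}\gamma}\big(8|\nabla G_p|_{g_s}^2+R_{g_s}G_p^2\big)\,dv_{g_s}\\
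&=\int\langle\operatorname{Ric}_{\bar g},G_p^4\gamma\rangle_{\bar g}\,dv_{\bar g}.
\end{align*}
Thus $\bar g$ is Ricci-flat on $M\setminus\Sigma$, and hence flat.
\end{proof}

\section{Application to the Yamabe problem}\label{sec existence}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $\Sigma_0$ be a stable component with the smallest angle, and write $\beta=\beta_0$. By Lemma \ref{criterion}, we may assume $Y(M,[g])=Y_*$. Lemma \ref{test} and Theorem \ref{PMT} then show that $A(p)=0$ and that $G_p^4g$ is flat on $M\setminus\Sigma$, for every $p\in\Sigma_0$. In particular, $g$ is locally conformally flat there. It remains to construct a minimizer.

Choose two distinct points $p,q\in\Sigma_0$, and put
\[
\bar g=G_p^4g,\qquad w=G_q/G_p,\qquad b=w^{-2}.
\]
Both $\bar g$ and $b^{-2}\bar g=G_q^4g$ are flat on the connected manifold $M\setminus\Sigma$. Comparing their trace-free Ricci tensors shows that $\bar\nabla^2b$ is a multiple of $\bar g$. As $\bar g$ is flat, $\bar\nabla^2b=2c\,\bar g$ with $c$ constant. Comparing their scalar curvatures gives $2b\bar\Delta b=3|\bar\nabla b|^2$. Hence
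\[
|\bar\nabla w|^2=c\,w^4 ,
\]
and $c>0$ because $w$ is not constant.

The function $w$ tends to $0$ at $p$ and to $\infty$ at $q$. It is weakly $\bar g$-harmonic on $M\setminus\{p,q\}$, including along the edges. Green's identity for $G_p$ and $G_q$ gives
\[
\int\zeta(w)\,|\bar\nabla w|^2\,dv_{\bar g}=4\pi\beta\,G_p(q)\int_0^\infty\zeta,\qquad\zeta\in C_c^\infty(0,\infty).
\]
Put $d=G_p(q)/w$. The last two identities show that
\[
\operatorname{vol}_{\bar g}\{d\leq s\}=\frac{1}{c\,G_p(q)^2}\cdot\frac{4\pi\beta}3s^3\qquad\text{for all }s>0.
\]
Let $r$ be the radial coordinate at $q$. Near $q$ we have $d=(1+o(1))G_p(q)^2r$ and $\bar g=(1+o(1))G_p(q)^4g_\beta$. Letting $s\to0$, we find $c\,G_p(q)^2=1$. Therefore
\[
|\bar\nabla d|=1,\qquad\operatorname{vol}_{\bar g}\{d\leq s\}=\frac{4\pi\beta}3s^3,
\]
exactly as for the radial coordinate of the flat model. So $\psi=(1+d^2)^{-1/2}$ satisfies
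\[
8\int|\bar\nabla\psi|^2dv_{\bar g}=\beta^{2/3}Y_3\Big(\int\psi^6dv_{\bar g}\Big)^{1/3}.
\]

The functions $u_j=G_p\,(\psi-1/j)_+$ vanish near $p$, and $Q(u_j)=8\int_{\{\psi>1/j\}}|\bar\nabla\psi|^2dv_{\bar g}$. They are bounded in $H^1$ and increase to $u=G_p\psi$. Hence $u\in H^1$ and $Q(u)\leq Y_*\|u\|_6^2$. Thus $u$ is a minimizer.
\end{proof}

\section{The unstable examples}\label{sec examples}

We will construct metrics which satisfy, for some $c>0$ and some nonempty open set $\Omega\Subset M\setminus\Sigma$,
\begin{equation}\label{slack}
Q(u)\geq Y_*\|u\|_{2^*}^2+c\int_\Omega\big(|\nabla u|^2+u^2\big)\qquad\text{for all }u\in H^1(M).
\end{equation}

\begin{lemma}\label{consequence}
If $\Sigma$ is connected and \eqref{slack} holds, then $Y(M,[g])=Y_*$ and there is no minimizer. If moreover $n=3$, then $A(p)<0$ for all $p\in\Sigma$.
\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{criterion}, since a minimizer cannot vanish on $\Omega$.

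For the second, let $G'$ and $A'$ be the Green's function and the mass at $p$ for the potential $R-c\,\mathbf 1_\Omega$. By \eqref{slack}, the corresponding quotient is still at least $Y_*$. So Lemma \ref{test} and Remark \ref{potential} give $A'\leq0$. By the Green representation formula, $32\pi\beta\,(A'-A(p))=c\int_\Omega G_pG'>0$.
\end{proof}

\subsection{A comparison formula}

Let $(N,g_N)$ be a closed $(n-2)$-manifold, and let $ds^2+\phi_0(s)^2d\theta^2$ be a smooth rotationally symmetric surface with pole $s=0$. Let $\ell(s)$ be smooth and zero near $s=0$, with $0\leq\ell\leq\log(1/\beta)$. We compare
\[
g_0=ds^2+\phi_0^2\,d\theta^2+g_N,\qquad g=ds^2+(\beta e^\ell\phi_0)^2d\theta^2+g_N .
\]
The second metric has an edge of angle $2\pi\beta$ at $s=0$. Write $R_0$ and $dv_0$ for the scalar curvature and the volume form of $g_0$.

\begin{lemma}\label{comparison}
Let $1/2^*\leq\kappa\leq1/2$. Put $v=e^{\kappa\ell}u$, $m=e^{(1-2\kappa)\ell}\geq1$, and
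\[
\tilde R=R_0+(a\kappa-2)\ell''+(a\kappa-4)\frac{\phi_0'}{\phi_0}\ell'+(a\kappa-a\kappa^2-2)\ell'^2 .
\]
Then $|\nabla v|_g\geq|\nabla v|_{g_0}$, and on $Z=\{s\leq s_1\}$ we have
\begin{align*}
\int_Z\big(a|\nabla u|_g^2+R_gu^2\big)\,dv_g&=\beta\int_Zm\big(a|\nabla v|_g^2+\tilde Rv^2\big)\,dv_0-a\kappa\ell'(s_1)\int_{\partial Z}u^2\,dA_g,\\
\beta^{2/n}\|u\|^2_{L^{2^*}(Z,g)}&\leq\beta\,\|v\|^2_{L^{2^*}(Z,g_0)} .
\end{align*}
\end{lemma}

\begin{proof}
The gradient inequality holds because $\beta e^\ell\leq1$. We have $dv_g=\beta e^\ell dv_0$ and
\[
R_g=R_0-2\ell''-2\ell'^2-4\frac{\phi_0'}{\phi_0}\ell' .
\]
With $\psi=e^{-\kappa\ell}$,
\[
|\nabla u|^2=\psi^2|\nabla v|^2-v^2\psi\Delta_g\psi+\operatorname{div}_g(v^2\psi\nabla\psi).
\]
On functions of $s$, $\Delta_g=\partial_s^2+(\phi_0'/\phi_0+\ell')\partial_s$. It follows that $R_g-a\Delta_g\psi/\psi=\tilde R$, which gives the integral identity. Finally,
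\[
|u|^{2^*}dv_g=\beta e^{(1-2^*\kappa)\ell}|v|^{2^*}dv_0\leq\beta|v|^{2^*}dv_0,
\]
and $1-2/2^*=2/n$.
\end{proof}

\subsection{Dimension three and the proof of Theorem \ref{counter3}}

\begin{proof}[Proof of Theorem \ref{counter3}]
We first treat $M=\Sp^2\times\Sp^1$. Take $\phi_0=\sin s$, $N=\R/l\mathbb Z$ and $\kappa=\frac14$. Since $\int_{\pi/2}^\pi|\cot s|\,ds=\infty$, we can choose $\ell$ with
\[
\ell=0\ \text{ on }[0,\tfrac\pi2],\qquad 0\leq\ell'\leq-4\cot s\ \text{ on }[\tfrac\pi2,\pi),\qquad\ell=\log(1/\beta)\ \text{ near }\pi .
\]
Then $g$ is smooth at $s=\pi$. It is the product of a circle and a teardrop with one cone point. Here $a=8$, and
\[
\tilde R=2-2\ell'\cot s-\tfrac12\ell'^2\geq2 .
\]
Put $V=m-1$, a nonnegative function on $\Sp^2$ which is positive near $s=\pi$. Lemma \ref{comparison}, applied to the whole manifold, gives
\[
Q(u)\geq\beta\int\big(8|\nabla v|_{g_0}^2+(2+V)v^2\big)\,dv_0+\beta\int V\big(8|\nabla v|_{g_0}^2+v^2\big)\,dv_0 .
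\]
For $l$ large, Lemma \ref{long} in the Appendix bounds the first term below by $\beta Y_3\|v\|_6^2\geq Y_*\|u\|_6^2$. So \eqref{slack} holds, with $\Omega$ a neighborhood of $\{s=\pi\}$.

Now we add $M'$, using a long neck as in Kobayashi \cite{Ko}. Choose $g'$ on $M'$ with Yamabe constant greater than $Y_*$. Then
\[
Q_{g'}(u)\geq Y_*\|u\|_6^2+c\|u\|_{H^1(M')}^2
\]
for some $c>0$. Make $g$ and $g'$ flat near points $x\in\Omega$ and $x'\in M'$ by cutting off in normal coordinates on small balls. The metrics change by a uniformly small amount, and the scalar curvatures stay bounded. By the Sobolev inequality on a fixed ball, both inequalities persist with a smaller $c$.

Form the conformal connected sum at $x$ and $x'$ with neck $[-\Lambda,\Lambda]\times\Sp^2$. The neck embeds conformally as an annulus in each of the two flat balls. Choose $\vartheta$ equal to $0$ on the side of $x$ and to $\pi/2$ on the side of $x'$, with $|\nabla\vartheta|\leq1/\Lambda$ on the cylinder. Let $u_1$ and $u_2$ be the functions on the two summands that correspond conformally to $u\cos\vartheta$ and $u\sin\vartheta$. Then
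\[
\|u\|_6^2\leq\|u_1\|_6^2+\|u_2\|_6^2,
\]
\[
Q(u)\geq Q_g(u_1)+Q_{g'}(u_2)-\frac8{\Lambda^2}\Big(\int\frac{u_1^2}{r^2}+\int\frac{u_2^2}{r^2}\Big).
\]
The last two integrals are over the flat balls, and $r$ is the distance to the center. By Hardy's inequality, they are bounded by a constant times $\|u_1\|_{H^1(\Omega)}^2+\|u_2\|_{H^1(M')}^2$. So for $\Lambda$ large, \eqref{slack} holds on the connected sum, with $\Omega$ a ball in $M'$ away from the neck. Lemma \ref{consequence} finishes the proof.
\end{proof}

\subsection{The classification for knots}

\begin{proof}[Proof of Corollary \ref{knots}]
Assume (ii). If the meridian is nontrivial, then $\Sigma$ is stable and Theorem \ref{existence} applies. Suppose instead that $M$ has no metric of positive scalar curvature. If $Y(M,[g])>0$, then Lemma \ref{smoothing}(iii) with $V=0$ shows that $L_{g_\epsilon}$ is positive, which is impossible. So $Y(M,[g])\leq0<Y_*$, and Lemma \ref{criterion} applies.

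Assume that (ii) fails. By Dehn's lemma, some embedded sphere $S$ meets $\Sigma$ transversely once. A regular neighborhood of $S\cup\Sigma$ is $\Sp^2\times\Sp^1$ minus a ball, and in it $\Sigma=\{\mathrm{pt}\}\times\Sp^1$. Thus $M=(\Sp^2\times\Sp^1)\#M'$ as in Theorem \ref{counter3}.

By Gromov--Lawson \cite{GL} and Perelman's geometrization, a closed orientable $3$-manifold has a metric of positive scalar curvature if and only if it is a connected sum of spherical space forms and copies of $\Sp^2\times\Sp^1$. By uniqueness of the prime decomposition, this property passes from $M$ to $M'$. Hence $\sigma(M')>0$, and Theorem \ref{counter3} shows that (i) fails for small $\beta$.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{countern}]
Take $\phi_0=\sinh s$ and $N=\Sp^{n-2}$. Then $g_0$ is the metric of $\mathbb H^2\times\Sp^{n-2}$, which is conformal to $\Sp^n\setminus\Sp^1$. So, for compactly supported $v$,
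\begin{equation}\label{model}
\int e_0(v)\,dv_0\geq Y_n\|v\|_{2^*}^2,\qquad e_0(v):=a|\nabla v|_{g_0}^2+R_0v^2 .
\end{equation}
Below, the constants $c$ and $C$ do not depend on $\beta$.

\medskip
\textbf{Step 1: the metric.} Fix $\kappa\in(2/a,1/2)$; note that $2/a>1/2^*$. Let $\ell=0$ for $s\leq1$ and $\ell=e^{-1/(s-1)}$ for $s>1$. As $s\downarrow1$, the quantity $\ell+\ell'+\ell'^2$ is negligible compared with $\ell''$. Since $a\kappa>2$, we can fix $s_1>1$ such that $m\tilde R\geq R_0$ on $[0,s_1]$. For small $\beta$, use the metric $g$ of Lemma \ref{comparison} on $Z=\{s\leq s_1\}$.

Put $\phi=\beta e^\ell\sinh s$ and $b=\phi(s_1)$, so that $b$ is comparable to $\beta$. We continue $\phi$ beyond $s_1$ by solving $\phi''=-K\phi$. Here $K$ interpolates smoothly on $[s_1,s_1+b^2]$ between the previous curvature and a constant $K_1$, and equals $K_1$ afterwards.

Suppose $b^2K_1\in[\frac12,2]$. Then $\phi(s_1+bx)/b$ is $C^1$-close to $\cos(b\sqrt{K_1}\,x)$ when $\beta$ is small. By the intermediate value theorem, we can choose $K_1=(1+o(1))b^{-2}$ so that $\phi'=-1$ at the first zero of $\phi$. The surface then closes smoothly, with a cap that is uniformly bi-Lipschitz to a hemisphere of radius $b$. This defines $g$ on $\Sp^2\times\Sp^{n-2}$.

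\medskip
\textbf{Step 2: the cap.} Let $P$ be the product of the cap with $\Sp^{n-2}$. On $P$ we have $R\geq-C$, and $R\geq b^{-2}$ for $s\geq s_1+b^2$. The Poincar\'e inequality on the cap gives
\[
\int_P a|\nabla u|^2+Ru^2\geq c\int_P|\nabla u|^2+b^{-2}u^2 .
\]
By the trace and Sobolev inequalities at scale $b$, the right side controls both $b^{-1}\int_{\partial Z}u^2$ and $\|u\|^2_{L^{2^*}(P)}$. Also $Y_*\to0$ as $\beta\to0$. So, for any fixed $\Lambda$ and all small $\beta$,
\begin{equation}\label{cap}
\int_Pa|\nabla u|^2+Ru^2\geq\Lambda\int_{\partial Z}u^2\,dA_g+Y_*\|u\|_{L^{2^*}(P)}^2+c\int_P\big(|\nabla u|^2+u^2\big).
\end{equation}

\medskip
\textbf{Step 3: the region $Z$.} Put $x=s_1-s$ and $J=\{0\leq x\leq\delta\}$, where $\delta<(s_1-1)/2$ will be chosen later. On $J$ we have $m-1\geq c_0$, with $c_0>0$ independent of $\delta$. Write
\[
\mathcal D=\int_J|\nabla v|_g^2\,dv_0,\qquad\mathcal B=\int_{\partial Z}v^2\,dA_{g_0}.
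\]
Then $\beta\mathcal B$ is comparable to $\int_{\partial Z}u^2dA_g$. By Lemma \ref{comparison},
\begin{equation}\label{inner}
\frac1\beta\int_Z\big(a|\nabla u|^2+Ru^2\big)\,dv_g\geq\int_Ze_0(v)\,dv_0+c_0\mathcal D-C\mathcal B .
\end{equation}

Choose $\vartheta(x)$ with $\vartheta=0$ for $x\geq\delta$, $\vartheta=\pi/2$ for $x\leq\delta e^{-1/\delta}$, and $|\vartheta'|\leq2\delta/x$. The Poincar\'e and Hardy inequalities in the variable $x$, applied to $v-v|_{x=0}$, give
\begin{equation}\label{hardy}
\int_Jv^2\,dv_0\leq C\delta^2\mathcal D+C\mathcal B,\qquad\int_J\vartheta'^2v^2\,dv_0\leq C\delta^2\mathcal D+C_\delta\mathcal B .
\end{equation}
We have $e_0(v)=e_0(v\cos\vartheta)+e_0(v\sin\vartheta)-a\vartheta'^2v^2$. The function $v\cos\vartheta$ vanishes near $\partial Z$, so \eqref{model} applies to it. Dropping the gradient term of $v\sin\vartheta$, we obtain
\begin{equation}\label{cut}
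\int_Ze_0(v)\,dv_0\geq Y_n\|v\|^2_{L^{2^*}(Z\setminus J,g_0)}-C\delta^2\mathcal D-C_\delta\mathcal B .
\end{equation}

To estimate $v$ on $J$, use the Sobolev inequality at scale $\delta$ for the metric $dx^2+\delta^2d\theta^2+g_N$. Its volume form is comparable to $\delta\,dv_0$. When $\beta\leq\delta$, the norm of $\nabla v$ in this metric is at most $C|\nabla v|_g$. Hence, by \eqref{hardy},
\begin{equation}\label{layer}
\|v\|_{L^{2^*}(J,g_0)}^2\leq C\delta^{2/n}\Big(\mathcal D+\delta^{-2}\int_Jv^2\,dv_0\Big)\leq C\delta^{2/n}\mathcal D+C_\delta\mathcal B .
\end{equation}

Fix $\delta$ so small that $c_0\mathcal D$ absorbs the multiples of $\mathcal D$ in \eqref{cut} and in $Y_n$ times \eqref{layer}. Then \eqref{inner} and the norm comparison in Lemma \ref{comparison} give
\[
\int_Z\big(a|\nabla u|^2+Ru^2\big)\,dv_g\geq Y_*\|u\|_{L^{2^*}(Z)}^2-C_\delta\int_{\partial Z}u^2\,dA_g .
\]
Add \eqref{cap} with $\Lambda=C_\delta$. Since $\|u\|_{2^*}^2\leq\|u\|_{L^{2^*}(Z)}^2+\|u\|_{L^{2^*}(P)}^2$, this proves \eqref{slack} for all small $\beta$. Lemma \ref{consequence} finishes the proof.
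\end{proof}

\section{Appendix}

\subsection{A sharp Sobolev inequality on long circle products}

The following inequality was used in the proof of Theorem \ref{counter3}.

\begin{lemma}\label{long}
Let $V\geq0$ be a smooth function on $\Sp^2$, not identically zero. If $l$ is sufficiently large, then every $v\in H^1(\Sp^2\times\R/l\mathbb Z)$ satisfies
\[
\int8|\nabla v|^2+(2+V)v^2\geq Y_3\|v\|_6^2 .
\]
\end{lemma}

\begin{proof}
Suppose the infimum $\mu$ of the quotient is less than $Y_3$. By Aubin's argument \cite{Au}, it is attained by a smooth $v>0$ with $\|v\|_6=1$, and
\[
-8\Delta v+(2+V)v=\mu v^5,\qquad0<\mu<Y_3 .
\]
Let $\Lambda$ be a large integer and let $\eta>0$ be small. For $l\geq2(\Lambda+4)/\eta$, we may translate in $t$ so that $\int_{\Sp^2\times[-2,\Lambda+2]}v^6\leq\eta$.

For small $\eta$, the standard $\epsilon$-regularity estimate for this equation gives $v\leq C\eta^{1/6}$ on $\Sp^2\times[-1,\Lambda+1]$. The Harnack inequality then applies on each slab of unit length in $Z=\Sp^2\times[0,\Lambda]$. Summing over the slabs,
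\[
\int_ZVv^2\geq c\int_Zv^2 .
\]
The constants $c$ and $C$ do not depend on $l$, $\Lambda$ or $\eta$.

Lift $v$ to $\Sp^2\times\R$, and put $\vartheta(t)=\pi t/(2\Lambda)$. Let $\tilde v$ equal $v\sin\vartheta(t)$ on $[0,\Lambda]$, $v$ on $[\Lambda,l]$, $v\cos\vartheta(t-l)$ on $[l,l+\Lambda]$, and zero elsewhere. The cylinder is conformal to a twice punctured sphere, so
\[
Y_3\Big(1-\int_Zv^6\Big)\leq Y_3\|\tilde v\|_6^2\leq\int8|\nabla\tilde v|^2+2\tilde v^2=\mu-\int Vv^2+\frac{2\pi^2}{\Lambda^2}\int_Zv^2 .
\]
Therefore
\[
Y_3\leq\mu-\Big(c-\frac{2\pi^2}{\Lambda^2}-C\eta^{2/3}\Big)\int_Zv^2 .
\]
For $\Lambda$ large and $\eta$ small, this contradicts $\mu<Y_3$.
\end{proof}

\end{document}
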